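\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\gibbs}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Convergence of the overlap to the Parisi measure\\ for all mixed $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the overlaps of spin glasses on the hypercube, with no perturbation added to the Hamiltonian. For every mixed $p$-spin model, at every temperature and external field, we show that the overlap array converges to that of the Ruelle cascade of the Parisi measure (in absolute value, if the model is even). This was known for generic models and for even models, but not, for instance, for the pure $3$-spin model at low temperature. The limit is unchanged by any subexponential reweighting that is independent of the disorder. We also prove that the overlaps converge and synchronize in connected multi-species Sherrington--Kirkpatrick models at zero field, convex or not. The proof uses the cavity relation between a spin and its local field to express the law of the overlap through self-averaging observables of a single configuration.
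\end{abstract}

\section{Introduction}

Parisi's solution of mean field spin glasses \cite{Par79,Par83} makes two predictions. The first is a formula for the free energy as a minimum over probability measures on $[0,1]$. The second is that the minimizer is the limiting law of the overlap. To state this precisely, let
\[
H_N(\sigma)=\sum_{p\ge2}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad \sigma\in\Sigma_N=\{-1,1\}^N,
\]
where the couplings $g$ are independent standard Gaussians, the $\beta_p\ge0$ are not all zero, and $\sum2^p\beta_p^2<\infty$. Put $\xi(x)=\sum\beta_p^2x^p$. For $h\in\R$, the Gibbs measure is
\[
\mu_N(\sigma)=Z_N^{-1}\exp\Big(H_N(\sigma)+h\sum_i\sigma_i\Big).
\]
Independent samples $\sigma^1,\sigma^2,\dots$ from $\mu_N$ are called replicas, $\gibbs\cdot$ is the average over them, and $R_{ll'}=\sigma^l\cdot\sigma^{l'}/N$ are their overlaps.

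The first prediction is a theorem for every $\xi$ \cite{Gue03,Tal06,Pan14}. The minimizer $\zeta$ is unique \cite{AC15} and is called the Parisi measure. The second prediction, in its full form, says that $(R_{ll'})_{l\ne l'}$ converges in law to the overlap array $Q^\zeta$ of the Ruelle probability cascade with $Q^\zeta_{12}\sim\zeta$. This array is characterized by the Ghirlanda--Guerra identities \cite{GG98},
\begin{equation}\label{eq:GG}
m\,\E F\psi(Q_{1,m+1})=\E F\;\E\psi(Q_{12})+\sum_{l=2}^m\E F\psi(Q_{1l}),
\end{equation}
where $m\ge1$, $\psi$ is continuous, and $F$ is a bounded function of $(Q_{ll'})_{l\neq l'\le m}$. We recall these notions in Appendix~\ref{app:known}.

Two routes to the second prediction are known. The older one differentiates the free energy in $\beta_p$. For each $p$ with $\beta_p>0$, this identifies the $p$-th moment of the overlap \cite{Pan08} and gives \eqref{eq:GG} for $\psi(x)=x^p$ \cite{Pan10}. It settles the question for \emph{generic} models, those in which these powers and the constants span a dense subspace of $C([-1,1])$ \cite{Pan13,PanBook}. The newer route is due to Aronow and Lopatto \cite{AL26}, who recently proved the prediction for all \emph{even} $\xi$, the Sherrington--Kirkpatrick (SK) model included. Their proof goes through interpolation bounds for several coupled replicas, a tool that is tied to the convexity of $\xi$ on $[-1,1]$. To our knowledge, the question has remained open for general models with odd interactions, the simplest being the pure $3$-spin model.

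Our main result is that no assumption on $\xi$ is needed. An even model at zero field is invariant under $\sigma\mapsto-\sigma$, so we set $\bar R_{ll'}=|R_{ll'}|$ if $\xi$ is even, and $\bar R_{ll'}=R_{ll'}$ otherwise.

\begin{thm}\label{thm:main}
For every $\xi$ and $h$, the law of $(\bar R_{ll'})_{l\ne l'}$ under $\E\mu_N^{\otimes\infty}$ converges to that of $Q^\zeta$. In particular, the law of $\bar R_{12}$ converges to the Parisi measure.
\end{thm}

It is customary to enforce \eqref{eq:GG} by adding a carefully chosen small term to the Hamiltonian. We show that such terms have no effect on the limit, however they are chosen. Let $U_N:\Sigma_N\to[-\infty,\infty)$ be a random function, not identically $-\infty$ and independent of the couplings. Let $\mu_N^U$ be the probability measure proportional to $e^{U_N}\mu_N$. We call $U$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\frac1N\log\max_\sigma\frac{\mu^U_N(\sigma)}{\mu_N(\sigma)}\to0\quad\text{in probability.}
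\end{equation}

\begin{thm}\label{thm:stable}
Theorem~\ref{thm:main} holds with $\mu_N^U$ in place of $\mu_N$, for every admissible $U$.
\end{thm}

The argument makes no use of convexity, and so it also applies to models with several species. Partition the sites into $V_1,\dots,V_d$, where $d\ge2$ and $|V_s|/N\to\lambda_s>0$. Let $h=0$ and
\begin{equation}\label{eq:multi}
H_N(\sigma)=\frac1{\sqrt N}\sum_{s,s'\le d}\beta_{ss'}\sum_{i\in V_s,\,j\in V_{s'}}g_{ij}\sigma_i\sigma_j,\qquad R^s_{ll'}=\frac1{|V_s|}\sum_{i\in V_s}\sigma^l_i\sigma^{l'}_i .
\end{equation}
We assume that $\beta_{ss'}=\beta_{s's}\ge0$ and that the graph $\{(s,s'):\beta_{ss'}>0\}$ is connected. The bipartite SK model is the case $d=2$, $\beta_{11}=\beta_{22}=0$. Panchenko \cite{Pan15} showed that a suitable perturbation synchronizes the overlaps of the different species along subsequences. We remove both the perturbation and the subsequence.

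\begin{thm}\label{thm:multi}
For the model \eqref{eq:multi} there are a probability measure $\zeta$ on $[0,1]$ and nondecreasing continuous functions $L_1,\dots,L_d$ such that
\[
\big(|R^s_{ll'}|\big)_{s\le d,\ l\ne l'}\to\big(L_s(Q^\zeta_{ll'})\big)_{s\le d,\ l\ne l'}
\]
in distribution. The same limit holds under $\mu_N^U$ for every admissible $U$.
\end{thm}

We end with some remarks, and then describe the proof.

\begin{rem}
For even $\xi$, Theorem~\ref{thm:main} is contained in \cite{AL26}, which also describes the signs of the overlaps. We do not use that result. For pure odd $p$, Theorem~\ref{thm:main} turns results about the Parisi measure, such as those of Zhou on the Gardner transition \cite{Zhou26}, into results about the Gibbs measure.
\end{rem}

\begin{rem}\label{rem:adm}
Any $U$ that is independent of the couplings and has $\max|U_N|/N\to0$ in probability is admissible. At zero field one may also condition on an arbitrary deterministic set of $2^{N-o(N)}$ configurations, for example on the bisections $\{\sum\sigma_i=0\}$. See Lemma~\ref{lem:cond}.
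\end{rem}

\begin{rem}
Jagannath's decomposition of $\Sigma_N$ into clusters with cascade weights \cite{Jag17} requires the convergence of the overlap distribution and the identities \eqref{eq:GG} in the limit. It is therefore available for every $\xi$ that is not even.
\end{rem}

\begin{rem}
We obtain no rate of convergence, and we do not treat spherical models. In Theorem~\ref{thm:multi} we do not describe the limit as the optimizer of a variational problem. Convergence along the full sequence there relies on the existence of the limiting free energy, which is due to Chen, Issa and Mourrat \cite{CIM25}.
\end{rem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Our starting point is the derivation of the Thouless--Anderson--Palmer equations by Auffinger and Jagannath \cite{AJ19}. They treat a fixed coordinate as a cavity coordinate, at the cost of a tilt of the Gibbs measure. They find that, within a pure state, the mean of a spin is the hyperbolic tangent of its local field corrected by a reaction term. The structure of the overlaps is an input to their computation. We use the same mechanism in the opposite direction. Even when nothing is known about the overlaps, the reaction term is \emph{bounded}. Consequently, a spin with a very large cavity field simply takes the sign of that field.

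To see why this helps, take the SK model and two replicas $\sigma,\tau$. Let $w$ be a vector computed from $\sigma$ and the couplings. At a site $i$ where $z_i=\sum_jg_{ij}w_j/|w|$ is very large, the local field of $\tau$ is a positive multiple of $z_i\,(w\cdot\tau)$, up to a term of order one. Thus $\tau_i=\sgn(w\cdot\tau)$ at most such sites. These sites have a small but positive density, and they can be located without looking at $\tau$. Averaging over them gives a new vector $u$ with
\[
u\cdot\tau/N\approx\sgn(w\cdot\tau).
\]
This is proved in Section~\ref{sec:cavity}. Taking $w=\sigma$ gives the sign of the overlap $R$. Taking next $w=\sigma-qu$ tells us whether $|R|>q$. In this way nonlinear functions of $R$ become \emph{linear} functions of $\tau$, with coefficients that depend only on $\sigma$ and the couplings (Section~\ref{sec:read}). Large cavity fields are also used to separate overlap levels in \cite{AL26}, after the laws of the fields have been identified by interpolation. Here no such identification is needed.

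Gaussian integration by parts now produces \eqref{eq:GG} for a general $\psi$, except that the constant $\E\psi(Q_{12})$ is replaced by an observable $Y$ of the single replica $\sigma^1$. In Section~\ref{sec:conc} we show that $Y$ is exponentially concentrated. The reason is that the law of the couplings given $\sigma^1$ is strongly log-concave, and the gauge transformation \cite{Nis01} removes most of its dependence on $\sigma^1$. (For another use of the convexity of $\log Z_N$ in the couplings, see \cite{Che23}.) Exponential concentration survives any admissible reweighting. Hence $\E\gibbs{\psi(R_{12})}$ is asymptotically the same as in a nearby generic model, where it is known. This last step is carried out in Section~\ref{sec:GG}.

\section{Spins and local fields at a cavity coordinate}\label{sec:cavity}

In this section we show that spins with large cavity fields report the sign of a linear form. We first fix notation that covers both classes of models.

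For the mixed $p$-spin model we put $d=1$ and $V_1=\{1,\dots,N\}$. We \emph{fix} an index $p$ with $\beta_p>0$, chosen odd if possible, and write $\beta_{11}=\beta_p$. For the model \eqref{eq:multi} we put $p=2$. Two species are \emph{adjacent} if $\beta_{ss'}>0$, so that when $d=1$ the only species is adjacent to itself. Let $\bar\beta=\max\beta_{ss'}$. For a set of sites $I$, let $R_I(\sigma,\tau)=|I|^{-1}\sum_{i\in I}\sigma_i\tau_i$, and let $R=(R_{V_s})_{s\le d}=(R^s)_{s\le d}$. A coupling \emph{contains} $i$ if $i$ is one of its indices. The terms of $H_N(\rho)$ whose coupling contains a given site have total variance at most a constant $C_0$. For $d=1$ one can take $C_0=\xi'(1)$.

We denote by $\bP$ the joint law of the couplings and of two replicas $\sigma,\tau$ from $\mu_N$. A sequence of events is \emph{rare} if its $\bP$-probability is at most $e^{-cN}$ for some $c>0$ and all large $N$. A \emph{block} is a sequence of deterministic sets $I$, contained in one species, with $\liminf|I|/N>0$.

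If $p\ge3$, reserve the block $I_0=\{1,\dots,\lfloor N/2\rfloor\}$, and for $i,j\notin I_0$ define
\[
G_{ij}=G_{ij}(\sigma)=|I_0|^{-(p-2)/2}\sum_{k_3,\dots,k_p\in I_0}g_{ijk_3\dots k_p}\sigma_{k_3}\cdots\sigma_{k_p},\qquad \omega(\rho)=R_{I_0}(\sigma,\rho)^{p-2}.
\]
Let $b_{11}=\beta_{11}(|I_0|/N)^{(p-2)/2}$. If $p=2$, let $I_0=\emptyset$, $G_{ij}=g_{ij}$, $\omega=1$ and $b_{ss'}=\beta_{ss'}$. In both cases, for fixed $\sigma$ the $G_{ij}$ are independent standard Gaussians, and
\begin{equation}\label{eq:cov}
\Cov\big(G_{ij},H_N(\rho)\big)=N^{-1/2}b_{ss'}\,\omega(\rho)\rho_i\rho_j,\qquad i\in V_{s'},\ j\in V_s.
\end{equation}

Now let $I\subset V_{s'}\setminus I_0$ be a block. Let $w$ be a nonzero vector, supported on $V_s\setminus(I\cup I_0)$, that is a function of $\sigma$ and of the couplings with no index in $I$. Define
\[
z_i=\sum_jG_{ij}\frac{w_j}{|w|}\quad(i\in I),\qquad c(\rho)=b_{ss'}\,\omega(\rho)\frac{w\cdot\rho}{\sqrt N|w|}.
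\]
Note that $|c|\le\bar\beta$, and that $c(\rho)$ does not depend on the coordinates of $\rho$ in $I$. For $t,\kappa>0$, let $f_t(z)=\sgn(z)\min((|z|-t)_+,1)$, and let $u$ be the vector supported on $I$ with
\begin{equation}\label{eq:u}
u_i=\frac N{|I|}\,\frac{f_t(z_i)}{\max(\bar f,\kappa)},\qquad \bar f=\frac1{|I|}\sum_{j\in I}|f_t(z_j)|.
\end{equation}
We always have $\|u\|_1\le N$. The main result of this section is the following.

\begin{thm}\label{thm:sign}
For all $\delta,\eta>0$ there are $t,\kappa>0$ such that the event
\[
\big\{|c(\tau)|\ge\delta,\ |u\cdot\tau/N-\sgn c(\tau)|>\eta\big\}
\]
is rare.
\end{thm}

The proof rests on a one-site computation. For $i\in I$, let $\cF_i$ be generated by $\sigma$, by $(\tau_j)_{j\ne i}$, and by the couplings that do not contain $i$. Then $w$, $c(\tau)$ and the $z_j$ with $j\ne i$ are all $\cF_i$-measurable.

\begin{lem}[Cavity Lemma]\label{lem:cavity}
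We have
\begin{equation}\label{eq:tap}
\bE[\tau_i\mid\cF_i,z_i]=\tanh\big(h+c(\tau)z_i+\theta_i\big),\qquad|\theta_i|\le5C_0.
\end{equation}
Moreover, for each $t$ there is $\kappa(t)>0$, depending only on $t$ and the model, such that $\bP(|z_i|\ge t+1\mid\cF_i)\ge2\kappa(t)$.
\end{lem}

\begin{proof}
The law $\bP$ is the Gaussian law of the couplings multiplied by $\mu_N(\sigma)\mu_N(\tau)$. Fix $\sigma$ and the couplings that do not contain $i$. Under the Gaussian law of the remaining couplings, $z_i$ is standard, and its covariance with $H_N(\rho)$ is $\rho_ic(\rho)$ by \eqref{eq:cov}. We may therefore write
\[
H_N(\rho)=H'(\rho)+\rho_ic(\rho)z_i+H^\perp(\rho).
\]
Here $H'$ is fixed and does not depend on $\rho_i$. The process $H^\perp$ is centered Gaussian and independent of $z_i$, and its covariance $\Gamma$ satisfies $|\Gamma|\le C_0$. The conditional density of $(z_i,\tau_i)$ given $\cF_i$ is then proportional to
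\[
e^{-z^2/2}\,e^{\sigma_ic(\sigma)z+\tau_i(h+c(\tau)z)}\Lambda(z,\tau_i),\qquad \Lambda(z,\tau_i)=\E^\perp\big[e^{H^\perp(\sigma)+H^\perp(\tau)}Z_N^{-2}\big],
\]
where $\E^\perp$ averages over $H^\perp$.

Let $\Lambda_0(z)=\E^\perp Z_N^{-2}$. By the Cameron--Martin formula, the exponential in $\Lambda$ can be traded for a factor in $[1,e^{2C_0}]$ and a shift of $H^\perp$ by $\Gamma(\sigma,\cdot)+\Gamma(\tau,\cdot)$. This shift changes $\log Z_N$ by at most $2C_0$. Hence
\[
e^{-4C_0}\le\Lambda(z,\pm1)/\Lambda_0(z)\le e^{6C_0},
\]
which gives \eqref{eq:tap}.

Since $|c|\le\bar\beta$, we also have $|\log(\Lambda_0(z)/\Lambda_0(0))|\le2\bar\beta|z|$. Given $\cF_i$ and $\tau_i$, the density of $z_i$ is thus proportional to $e^{-z^2/2+\varphi(z)}$ with $|\varphi(z)|\le6C_0+4\bar\beta|z|$. The second claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sign}}]
Let $\epsilon=\eta/4$. Choose $t$ so that $e^{2|h|+10C_0-2\delta t}\le\epsilon$, and let $\kappa=\kappa(t)$. Given all the other $z_j$, the event $|f_t(z_i)|=1$ has probability at least $2\kappa$. By the Azuma--Hoeffding inequality, $\{\bar f<\kappa\}$ is rare.

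Next, condition on $\sigma$, $w$, $(z_i)_{i\in I}$ and $(\tau_j)_{j\notin I}$. These determine $c(\tau)$, and we suppose that $|c(\tau)|\ge\delta$. Let
\[
X_i=|f_t(z_i)|\,\mathbf 1\{\tau_i\ne\sgn(c(\tau)z_i)\}.
\]
By \eqref{eq:tap}, the mean of $X_i$ given in addition all the other spins of $\tau$ is at most $\epsilon|f_t(z_i)|$. By Azuma--Hoeffding again, $\sum_{i\in I}X_i\le\epsilon(\bar f+\kappa)|I|$ outside a rare event. If this holds and $\bar f\ge\kappa$, then
\[
\Big|\frac{u\cdot\tau}N-\sgn c(\tau)\Big|=\frac{2\sum_iX_i}{\bar f\,|I|}\le4\epsilon=\eta.\qedhere
\]
\end{proof}

\section{Functions of the overlap as linear forms}\label{sec:read}

In this section we iterate Theorem~\ref{thm:sign}. Each iteration uses fresh sites, and we need to keep track of the regularity of the vectors that it produces.

A \emph{region} is a sequence of deterministic sets $K$, disjoint from $I_0$, such that $K\cap V_s$ is a block for every $s$. Any region can be split into finitely many disjoint regions. Let
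\[
\hat G_{ij}=\sigma_iG_{ij}(\sigma)\sigma_j,\qquad \cK=\{X:\|X\|_{\rm op}\le4\sqrt N\},
\]
where matrices are indexed by the sites outside $I_0$.

\begin{defn}
A \emph{probe} of species $s$ on a region $K$ is a vector $w_i=\sigma_i\hat w_i(\hat G)$, where $\hat w$ is a deterministic measurable map that satisfies the following for some $L$ independent of $N$.
\begin{enumerate}
\item The vector $\hat w(X)$ is supported on $K\cap V_s$ and depends only on $(X_{ij})_{i,j\in K}$.
\item For all $X$, $\|\hat w(X)\|_\infty\le L$.
\item For $X,X'\in\cK$, $|\hat w(X)-\hat w(X')|\le L\|X-X'\|_F$, where $\|\cdot\|_F$ is the Frobenius norm.
\end{enumerate}
\end{defn}

Fix a species $r$. On the set $\{x\in[-1,1]^d:x_r\ne0\}$, define
\[
e=\sgn x_r,\qquad\chi=e^{p+1}.
\]
Thus $\chi=e$ if $p$ is even, and $\chi=1$ if $p$ is odd.

\begin{defn}
Let $\cL_s$ be the set of bounded functions $\ell$ on $\{x_r\ne0\}$ with the following property. There is a constant $B$ such that, for all $\delta,\eta>0$ and every region $K$, some probe $w$ of species $s$ on $K$ satisfies $\|w\|_1\le BN$ and makes the event
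\[
\big\{|R^r|\ge\delta,\ |w\cdot\tau/N-\ell(R)|>\eta\big\}
\]
rare. Here $R=R(\sigma,\tau)$.
\end{defn}

Each $\cL_s$ is a vector space. It contains the coordinate $x_s$: take $w=(N/|I|)\sigma\mathbf 1_I$ with $I=K\cap V_s$, and use item 1 of Lemma~\ref{lem:rare}. Our goal is the following result.

\begin{thm}\label{thm:read}
For all $s\le d$, $a\in\R^d$ and $\phi\in C^1(\R)$, the function $e\,\phi(\chi\,a\cdot x)$ belongs to $\cL_s$.
\end{thm}

We begin by restating Theorem~\ref{thm:sign} in this language.

\begin{lem}\label{lem:gate}
Let $s,s'$ be adjacent and let $\ell\in\cL_s$. For all $\delta,\eta>0$ and every region $K$, there is a probe $u$ of species $s'$ on $K$, with $\|u\|_1\le N$, such that the event
\[
\big\{|R^r|\ge\delta,\ |\ell(R)|\ge\delta,\ |u\cdot\tau/N-e(R)^p\sgn\ell(R)|>\eta\big\}
\]
is rare.
\end{lem}

\begin{proof}
Split $K$ into disjoint regions $K_1,K_2,K_3$. Let $w^1$ be a probe on $K_1$ for $\ell$, with parameters $\delta$ and $\delta/4$. Put
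\[
w=w^1+\tfrac\delta4\,\sigma\mathbf 1_{K_2\cap V_s}.
\]
The second term ensures that $C^{-1}\sqrt N\le|w|\le C\sqrt N$ for some $C$, and it changes $w\cdot\tau/N$ by at most $\delta/4$. The vector $w$ involves no coupling with an index in $I=K_3\cap V_{s'}$, so we may define $u$ by \eqref{eq:u}.

Suppose that $|R^r|\ge\delta$ and $|\ell(R)|\ge\delta$. Outside a rare event, $|w\cdot\tau/N-\ell(R)|\le\delta/2$. If $p\ge3$, then also $|R_{I_0}-R^r|\le\delta/2$ outside a rare event. Hence $\sgn c(\tau)=e(R)^p\sgn\ell(R)$, and $|c(\tau)|\ge\delta'$ for some $\delta'>0$ independent of $N$. We choose $t$ and $\kappa$ by applying Theorem~\ref{thm:sign} with $\delta'$ and $\eta$.

It remains to check that $u$ is a probe. Since $f_t$ is odd, $\sigma_iu_i$ is given by \eqref{eq:u} with $z$ replaced by $\hat z(\hat G)$, where $\hat z(X)=(X\hat w(X))_I/|\hat w(X)|$. Properties 1 and 2 follow. For $X,X'\in\cK$,
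\[
|\hat z(X)-\hat z(X')|\le\|X-X'\|_{\rm op}+4\sqrt N\cdot\frac{2|\hat w(X)-\hat w(X')|}{C^{-1}\sqrt N}\le C'\|X-X'\|_F.
\]
Finally, the map $z\mapsto u$ is Lipschitz uniformly in $N$, because $f_t$ is $1$-Lipschitz, $\bar f$ is $|I|^{-1/2}$-Lipschitz, and $|f_t|\le1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:read}}]
We first show that $\chi\in\cL_s$ for every $s$. Applying Lemma~\ref{lem:gate} to $\ell=x_r$ gives $\chi\in\cL_s$ for all $s$ adjacent to $r$. This suffices if $d=1$. If $d\ge2$, then $p=2$ and $\chi=e$. In this case Lemma~\ref{lem:gate} passes $e$ from any species to its neighbors, and connectivity finishes the argument.

We next claim that, for adjacent $s,s'$,
\begin{equation}\label{eq:closure}
\ell\in\cL_s,\quad\phi\in C^1(\R)\quad\Longrightarrow\quad e\,\phi(\chi\ell)\in\cL_{s'}.
\end{equation}
Let $M=\sup|\ell|+1$. For $|y|<M$,
\begin{equation}\label{eq:thresholds}
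\phi(y)=\frac{\phi(M)+\phi(-M)}2\sgn(y+M)+\frac12\int_{-M}^M\phi'(q)\sgn(y-q)\,dq.
\end{equation}
For each $q$ we have $\ell-q\chi\in\cL_s$ and $e^p\sgn(\ell-q\chi)=e\sgn(\chi\ell-q)$. Fix $\delta,\eta$ and $K$, and let $0<\theta<1$. Lemma~\ref{lem:gate} provides a probe $u^q$ on $K$, with $\|u^q\|_1\le N$, such that outside a rare event
\[
|u^q\cdot\tau/N-e\sgn(\chi\ell-q)|\le\theta\qquad\text{if }|R^r|\ge\delta\text{ and }|\chi\ell-q|\ge\theta .
\]
Here the functions are evaluated at $R$. Replace the integral in \eqref{eq:thresholds} by a Riemann sum over an equally spaced grid of mesh $\theta$, and form the corresponding linear combination $w$ of the $u^q$. At most two grid points are at distance less than $\theta$ from $\chi\ell$. For these we use $|u^q\cdot\tau/N|\le1$, and their total weight is $O(\theta)$. For small $\theta$, therefore, $w\cdot\tau/N$ is within $\eta$ of $e\,\phi(\chi\ell)$ on $\{|R^r|\ge\delta\}$, outside a rare event. Also $\|w\|_1\le BN$, where $B$ depends only on $M$ and $\phi$. This proves \eqref{eq:closure}.

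If $d=1$, the theorem is \eqref{eq:closure} with $\ell=ax$. If $d\ge2$, then \eqref{eq:closure} with $\phi(y)=y$ gives $\cL_s\subset\cL_{s'}$. All of these spaces are thus equal, and they contain $a\cdot x$. We conclude by applying \eqref{eq:closure} once more.
\end{proof}

\section{Concentration of single-replica observables}\label{sec:conc}

In this section we prove that regular functions of $\hat G$ are self-averaging.

\begin{thm}\label{thm:conc}
Let $\hat Y$ be a sequence of functions that are bounded by $L$ and $LN^{-1/2}$-Lipschitz on $\cK$, for the Frobenius norm. Then there are constants $y_N\in[-L,L]$ such that $\{|\hat Y(\hat G)-y_N|>\eta\}$ is rare for every $\eta>0$.
\end{thm}

\begin{proof}
The event $\{\hat G\notin\cK\}$ is rare by Lemma~\ref{lem:rare}. After extending $\hat Y$ from $\cK$, we may thus assume that both bounds hold everywhere.

Consider the gauge transformed couplings $\hat g_{i_1\dots i_k}=g_{i_1\dots i_k}\sigma_{i_1}\cdots\sigma_{i_k}$, and let $\hat H$ be the Hamiltonian built from them. The matrix $\hat G$ is a linear function of $\hat g$ of norm one, and this function does not depend on $\sigma$. Under $\bP$, the conditional law $\pi_\sigma$ of $\hat g$ given $\sigma$ has density proportional to
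\begin{equation}\label{eq:posterior}
\exp\Big(-\frac12|\hat g|^2+\hat H(\mathbf 1)-\log\sum_\rho e^{\hat H(\rho)+h\sum_i\sigma_i\rho_i}\Big).
\end{equation}
(For an infinite mixture, the terms of degree other than $p$ form a Gaussian vector in $\R^{\Sigma_N}$, which we write as a linear image of finitely many standard Gaussians.) The second term in the exponent is linear in $\hat g$, and the third is concave. Hence $\pi_\sigma$ is $1$-strongly log-concave. Let $y(\sigma)=\int\hat Y\,d\pi_\sigma$. The Bakry--\'Emery criterion and Herbst's argument \cite[Chapter 5]{Led01} give
\begin{equation}\label{eq:subgauss}
\int e^{\lambda(\hat Y-y(\sigma))}d\pi_\sigma\le e^{\lambda^2L^2/(2N)},\qquad\lambda\in\R.
\end{equation}
Thus $\{|\hat Y-y(\sigma)|>\eta\}$ is rare. If $h=0$, then $\pi_\sigma$ does not depend on $\sigma$, and the proof is complete.

Suppose now that $h\ne0$, so that $d=1$. If $\sigma$ and $\sigma'$ differ at $k$ sites, then $d\pi_{\sigma'}/d\pi_\sigma\le e^{4|h|k}$ by \eqref{eq:posterior}. Combining this with \eqref{eq:subgauss} and Jensen's inequality, and optimizing over $\lambda$, we obtain
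\begin{equation}\label{eq:holder}
|y(\sigma)-y(\sigma')|\le L\sqrt{8|h|k/N}.
\end{equation}
Let $m_*\in(-1,1)$ be the limiting magnetization from Lemma~\ref{lem:rare}. Let $\nu$ be the product measure on $\Sigma_N$ with mean $m_*$, and let $y_N$ be a median of $y$ under $\nu$. By \eqref{eq:holder} and the concentration of product measures in the Hamming distance,
\[
\nu(|y-y_N|>\eta)\le e^{-cN}
\]
for some $c=c(\eta)>0$ and all large $N$. The law of $\sigma$ under $\bP$ is exchangeable, so the probability of a configuration is at most the reciprocal of the number of configurations with the same magnetization. On the set $\{|N^{-1}\sum\sigma_i-m_*|\le\delta\}$, this law is therefore at most $(N+1)e^{C\delta N}\nu$, where $C$ depends only on $m_*$. The complement of this set is rare. Taking $\delta<c/C$ shows that $\{|y(\sigma)-y_N|>\eta\}$ is rare.
\end{proof}

\section{The Ghirlanda--Guerra identities and the limit of the overlap}\label{sec:GG}

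We now combine the results of the previous sections. Let $\gibbs\cdot_U$ denote the average over replicas from $\mu_N^U$. Let $\mathcal C$ be the space of continuous functions on $[-1,1]^d$ if $p$ is odd, and the subspace of those with $\psi(-x)=\psi(x)$ if $p$ is even. In this section $R_{ll'}$ stands for the vector $R(\sigma^l,\sigma^{l'})$.

\begin{thm}\label{thm:GG}
Let $U$ be admissible and let $\psi\in\mathcal C$. Then
\begin{equation}\label{eq:same}
\E\gibbs{\psi(R_{12})}_U-\E\gibbs{\psi(R_{12})}\to0 .
\end{equation}
Furthermore, for every $m\ge1$ and all functions $F=F_N(\sigma^1,\dots,\sigma^m)$ with $|F|\le1$,
\begin{equation}\label{eq:GGU}
m\,\E\gibbs{F\psi(R_{1,m+1})}_U-\E\gibbs F_U\,\E\gibbs{\psi(R_{12})}_U-\sum_{l=2}^m\E\gibbs{F\psi(R_{1l})}_U\to0.
\end{equation}
\end{thm}

We defer the proof to the end of the section, and first deduce the main results.

\subsection{Proofs of the main theorems}

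\begin{proof}[\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:stable}}]
Since $U=0$ is admissible, it suffices to prove Theorem~\ref{thm:stable}. Let $H_N^*$ be an independent mixed Hamiltonian with mixture $\xi^*(x)=\sum_{k\ge2}4^{-k}x^k$. For $\epsilon>0$, the Hamiltonian $H_N+\epsilon H^*_N$ has the generic mixture $\xi+\epsilon^2\xi^*$. By Theorem~\ref{thm:parisi}, its overlap distribution converges to its Parisi measure $\zeta_\epsilon$, and $\zeta_\epsilon\to\zeta$ as $\epsilon\to0$. Choose $\epsilon_N\to0$ so slowly that the overlap distribution of $H_N+\epsilon_NH_N^*$ converges to $\zeta$. Since $\E\max|H_N^*|\le CN$, the perturbation $\epsilon_NH_N^*$ is admissible. Applying \eqref{eq:same} to this perturbation and to $U$, we find that the law of $\bar R_{12}$ under $\E(\mu_N^U)^{\otimes2}$ converges to $\zeta$.

Suppose that $\xi$ is not even, so that $p$ is odd. By \eqref{eq:GGU}, every subsequential limit of $(R_{ll'})$ satisfies \eqref{eq:GG}. By item 1 of Theorem~\ref{thm:arrays}, it has the law of $Q^\zeta$. If $\xi$ is even, we apply the same argument to the positive semidefinite array $(R_{ll'}^2)$. Its limit has the law of $((Q^\zeta_{ll'})^2)$, since the latter array is also positive semidefinite, satisfies \eqref{eq:GG}, and has the same marginal.
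\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:multi}}]
Let $\psi$ be a monomial in $d$ variables of even degree at least two. Let $H_N^\psi$ be an independent centered Gaussian process with covariance $N\psi((|V_s|R^s/N)_s)$. By Theorem~\ref{thm:CIM}, the free energy of $H_N+\epsilon H_N^\psi$ has a limit. It is convex in $\epsilon$, so its derivative converges for all $\epsilon$ outside a countable set. By Gaussian integration by parts, this means that $\E\gibbs{\psi(R_{12})}_{\epsilon H^\psi}$ converges for almost every $\epsilon>0$. Take a sequence of such values of $\epsilon$, tending to zero, along which these limits converge. A diagonal argument gives $\epsilon_N\to0$ such that $\E\gibbs{\psi(R_{12})}_{\epsilon_NH^\psi}$ converges as $N\to\infty$ through all integers. This perturbation is admissible. By \eqref{eq:same}, $\E\gibbs{\psi(R_{12})}_U$ converges for every admissible $U$, to a limit that does not depend on $U$. Hence the law of the vector $((R^s_{12})^2)_{s\le d}$ has a limit, which does not depend on $U$.

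The arrays $((R^s_{ll'})^2)$ are positive semidefinite. By \eqref{eq:GGU}, any joint subsequential limit $(T^s)_{s\le d}$ of them satisfies the hypothesis of item 2 of Theorem~\ref{thm:arrays}. Thus $T^s_{ll'}=\tilde L_s(T_{ll'})$, where $T=d^{-1}\sum_sT^s$ and the $\tilde L_s$ are nondecreasing and Lipschitz. By item 1 of the same theorem, $T$ has the law of $Q^\zeta$, where $\zeta$ is the law of $T_{12}$. The measure $\zeta$, and the functions $\tilde L_s$ on its support, are determined by the law of $(T^s_{12})_{s\le d}$. The limit is therefore unique, and the theorem holds with $L_s=\tilde L_s^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:GG}}

Both statements are linear in $\psi$, are preserved under uniform limits, and hold for constants. We claim that it suffices to consider
\begin{equation}\label{eq:psi}
\psi(x)=x_r^{p-1}\,e\,\phi(\chi\,a\cdot x),\qquad r\le d,\quad a\in\R^d,\quad\phi\in C^1(\R),
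\end{equation}
where $\psi=0$ if $x_r=0$. If $p$ is odd, then $d=1$ and $\chi=1$, and this family contains every $C^1$ function that vanishes near the origin. If $p$ is even, then \eqref{eq:psi} reads $|x_r|^{p-1}\phi(e\,a\cdot x)$. An even continuous function that vanishes near $\{x_r=0\}$ can be written as $|x_r|^{p-1}\Theta(ex)$ with $\Theta$ continuous, and $\Theta$ is a uniform limit of linear combinations of the functions $\exp(a\cdot x)$. By an even partition of unity, we obtain all even continuous functions that vanish near the origin. In both cases the claim follows.

Fix $\psi$ as in \eqref{eq:psi}, and let $\eta>0$. Let $r'$ be adjacent to $r$, let $K,K'$ be disjoint regions, and let $I=K'\cap V_r$. For a probe $v=v(\sigma)$ of species $r'$ on $K$, define
\[
A(\sigma,\rho)=\omega(\rho)R_I(\sigma,\rho)\frac{v\cdot\rho}N,\qquad
W(\sigma)=\frac1{b_{rr'}\sqrt N\,|I|}\sum_{i\in I}\sum_j\sigma_iG_{ij}(\sigma)v_j .
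\]
We take for $v$ the probe given by Theorem~\ref{thm:read} for $e\,\phi(\chi\,a\cdot x)$, with small parameters $\delta$ and $\eta'$. Recall that $\|v\|_1\le BN$, where $B$ does not depend on these parameters. In particular $|A|\le B$. By Lemma~\ref{lem:rare}, $\omega(\tau)R_I(\sigma,\tau)$ is within $\min(\delta,\eta')$ of $(R^r)^{p-1}$ outside a rare event. Off this event, if $|R^r|<\delta$, then $A(\sigma,\tau)$ and $\psi(R)$ are both $O(\delta)$. If $|R^r|\ge\delta$, they differ by $O(\eta')$ outside a further rare event. We can thus choose $v$ so that
\begin{equation}\label{eq:rep}
\{|A(\sigma,\tau)-\psi(R(\sigma,\tau))|>\eta\}\quad\text{is rare.}
\end{equation}

Next, let $Y(\sigma)=A(\sigma,\sigma)-W(\sigma)$. Then $Y=\hat Y(\hat G)$, where
\[
\hat Y(X)=\frac1N\sum_j\hat v_j(X)-\frac1{b_{rr'}\sqrt N\,|I|}\,\mathbf 1_I\cdot X\hat v(X).
\]
Since $v$ is a probe, $\hat Y$ is bounded and $O(N^{-1/2})$-Lipschitz on $\cK$. Theorem~\ref{thm:conc} gives bounded constants $y_N$ such that
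\begin{equation}\label{eq:Yconc}
\{|Y(\sigma)-y_N|>\eta''\}\quad\text{is rare for every }\eta''>0.
\end{equation}
Observe that $A$, $W$ and $y_N$ were constructed with no reference to $U$.

We now pass to $\mu_N^U$. An event of $\bP$-probability at most $e^{-cN}$ has probability at most
\[
e^{-cN/2}+\mathbb P\Big(\max_\sigma\frac{\mu_N^U(\sigma)}{\mu_N(\sigma)}>e^{cN/4}\Big)
\]
when the two replicas are drawn from $\mu_N^U$. By \eqref{eq:adm}, this tends to zero. Also $|Y|\le C(1+N^{-1/2}\max_\sigma\|G(\sigma)\|_{\rm op})$, which is bounded in $L^2$ by Lemma~\ref{lem:rare}. Hence \eqref{eq:rep} and \eqref{eq:Yconc} yield
\begin{equation}\label{eq:L1}
\varlimsup_{N\to\infty}\E\gibbs{|A(\sigma^1,\sigma^2)-\psi(R_{12})|}_U\le\eta,\qquad\E\gibbs{|Y(\sigma^1)-y_N|}_U\to0.
\end{equation}

Finally, condition on $U$ and on all couplings except those of degree $p$ whose first index lies in $I$. As $I$ is disjoint from $K\cup I_0$, this fixes $v(\sigma)$ for every $\sigma$. Then $W(\sigma)$ is a linear function of the remaining couplings, which are still independent standard Gaussians. By \eqref{eq:cov}, its covariance with $H_N(\rho)$ is $A(\sigma,\rho)$. Gaussian integration by parts gives
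\[
\E\gibbs{FW(\sigma^1)}_U=\E\Big\langle F\Big(\sum_{l=1}^mA(\sigma^1,\sigma^l)-mA(\sigma^1,\sigma^{m+1})\Big)\Big\rangle_U .
\]
The term $l=1$ combines with $W$ to give $Y$. Using \eqref{eq:L1}, we obtain
\begin{equation}\label{eq:almost}
\varlimsup_{N\to\infty}\Big|m\,\E\gibbs{F\psi(R_{1,m+1})}_U-\sum_{l=2}^m\E\gibbs{F\psi(R_{1l})}_U-y_N\,\E\gibbs F_U\Big|\le(2m-1)\eta .
\end{equation}
The case $m=1$, $F=1$ states that $\varlimsup|\E\gibbs{\psi(R_{12})}_U-y_N|\le\eta$. This holds for $U=0$ as well, with the same $y_N$. Since $\eta$ is arbitrary, \eqref{eq:same} follows. Substituting the same estimate into \eqref{eq:almost} proves \eqref{eq:GGU}. \qed

\appendix
\section{Appendix}

\subsection{Overlap arrays and Parisi measures}\label{app:known}

We collect here the results from the literature that are used above. By an \emph{array} we mean a random, symmetric, positive semidefinite array with entries in $[-1,1]$ and unit diagonal, whose law is invariant under finite permutations of the indices.

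\begin{thm}\label{thm:arrays}
\begin{enumerate}
\item {\rm(\cite{Pan13}, \cite[Chapter 2]{PanBook})} An array that satisfies \eqref{eq:GG} is ultrametric, and its law is determined by that of $Q_{12}$. For each probability measure $\zeta$ on $[0,1]$, there is such an array $Q^\zeta$ with $Q^\zeta_{12}\sim\zeta$. It is the array of the Ruelle cascade associated with $\zeta$.
\item {\rm(\cite{Pan15})} Let $T^1,\dots,T^d$ be jointly exchangeable arrays. Suppose that the vectors $Q_{ll'}=(T^s_{ll'})_{s\le d}$ satisfy \eqref{eq:GG} for all continuous $\psi$ on $[-1,1]^d$. Then each $T^s_{ll'}$, $l\neq l'$, is a deterministic, nondecreasing, Lipschitz function of $d^{-1}\sum_{s'}T^{s'}_{ll'}$.
\end{enumerate}
\end{thm}

For a probability measure $\nu$ on $[0,1]$, let $\Phi_\nu$ solve
\[
\partial_q\Phi=-\frac{\xi''(q)}2\big(\partial_{xx}\Phi+\nu([0,q])(\partial_x\Phi)^2\big),\qquad\Phi(1,x)=\log(2\cosh x).
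\]
The Parisi functional is $\mathcal P(\nu)=\Phi_\nu(0,h)-\frac12\int_0^1q\,\xi''(q)\nu([0,q])\,dq$.

\begin{thm}[\cite{Pan14,AC15}, {\cite[Chapter 3]{PanBook}}]\label{thm:parisi}
For every $\xi$ and $h$, $N^{-1}\E\log Z_N\to\min\mathcal P$, and the minimizer $\zeta$ is unique. The function $\Phi_\zeta(0,\cdot)$ is differentiable, with derivative in $(-1,1)$. If $\beta_k>0$, then $\E\gibbs{R_{12}^k}\to\int q^k\,d\zeta$. In particular, if $\beta_k>0$ for all $k\ge2$, the law of $R_{12}$ converges to $\zeta$.
\end{thm}

The functional $\mathcal P$ is weakly continuous. Replacing $\xi$ by $\xi+\epsilon^2\xi^*$ changes it by $O(\epsilon^2)$, uniformly in $\nu$. By compactness and uniqueness, the Parisi measure of the new mixture tends to $\zeta$ as $\epsilon\to0$.

\begin{thm}[\cite{CIM25}]\label{thm:CIM}
Let $H_N$ be a centered Gaussian process on $\Sigma_N$ with covariance $N\xi((|V_s|R^s/N)_{s\le d})$, where $\xi$ is a polynomial with nonnegative coefficients and $|V_s|/N\to\lambda_s>0$. Then $N^{-1}\E\log\sum_\sigma e^{H_N(\sigma)}$ converges.
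\end{thm}

\subsection{Some rare events}

\begin{lem}\label{lem:rare}
Let $\eta>0$.
\begin{enumerate}
\item For every block $I\subset V_s$, the event $\{|R_I(\sigma,\tau)-R^s(\sigma,\tau)|>\eta\}$ is rare.
\item The event $\{\max_\sigma\|G(\sigma)\|_{\rm op}>4\sqrt N\}$ is rare, and $\E\max_\sigma\|G(\sigma)\|_{\rm op}^2\le CN$.
\item If $d=1$ and $m_*=\partial_x\Phi_\zeta(0,h)$, the event $\{|N^{-1}\sum_i\sigma_i-m_*|>\eta\}$ is rare.
\end{enumerate}
\end{lem}

\begin{proof}
The variables $(\sigma_i\tau_i)_{i\in V_s}$ are exchangeable under $\bP$. The first item is thus Hoeffding's inequality for sampling without replacement.

For fixed $\sigma$, we have $\mathbb P(\|G(\sigma)\|_{\rm op}>(2+x)\sqrt N)\le e^{-Nx^2/2}$. A union bound over $\sigma$, for $x\ge2$, gives the second item.

For the third item, let $\mathcal F(h)$ be the limiting free energy as a function of the field. It is convex. With $\zeta$ held fixed, the Parisi formula gives
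\[
\mathcal F(h+x)-\mathcal F(h)\le\Phi_\zeta(0,h+x)-\Phi_\zeta(0,h)=m_*x+o(x).
\]
For $x>0$, Markov's inequality shows that
\[
\mu_N\Big(\frac1N\sum_i\sigma_i>m_*+\eta\Big)\le e^{-Nx(m_*+\eta)}\,\frac{Z_N(h+x)}{Z_N(h)}.
\]
Take $x$ small. By the Gaussian concentration of $\log Z_N$, the right side is at most $e^{-Nx\eta/2}$ outside an event of exponentially small probability. The lower tail is treated in the same way.
\end{proof}

\subsection{Admissible conditionings}

We verify the last assertion of Remark~\ref{rem:adm}.

\begin{lem}\label{lem:cond}
Let $h=0$, and let $S_N\subset\Sigma_N$ be deterministic sets with $|S_N|=2^{N-o(N)}$. Then $U_N=\log\mathbf 1_{S_N}$ is admissible.
\end{lem}

\begin{proof}
We must show that $N^{-1}\log\mu_N(S_N)\to0$ in probability. Gauge symmetry gives $\E\mu_N(S_N)=2^{-N}|S_N|=e^{-o(N)}$. The quantity $\log\mu_N(S_N)$ is a difference of two log-partition functions, so it deviates from its mean by more than $\delta N$ with probability at most $2e^{-c\delta^2N}$. If this mean were below $-2\delta N$ along a subsequence, we would have $\E\mu_N(S_N)\le e^{-\delta N}+2e^{-c\delta^2N}$ along it, which is a contradiction.
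\end{proof}

\end{document}
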